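# On the simple roots of hyperbolic root systems and cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be an even hyperbolic lattice whose discriminant group is generated by $\operatorname{rk}S-5$ elements. We bound the number of orbits of simple roots of $S$ in terms of cusp forms of weight $1+\operatorname{rk}S/2$. For lattices of elliptic type the bound is an exact formula. We deduce that the symmetry group of the Dynkin diagram of $II_{n,1}$ is transitive on the vertices for every $n\ge25$; for $n=25$ this is due to Conway. We also count smooth rational curves on K3 surfaces, and relate faces of higher codimension to Siegel modular forms.

## Introduction

Nikulin divides reflective hyperbolic lattices into elliptic, parabolic and hyperbolic types, and in [N3] he classifies the elementary lattices of hyperbolic type in rank three. In such classifications the simple roots are found one lattice at a time, by Vinberg's algorithm. Gritsenko–Nikulin [GN] and Borcherds [B3] proposed to explain the resulting polyhedra by automorphic forms. Their forms describe polyhedra with special Weyl vectors, and do not account for all reflective lattices. For a non-reflective lattice, such as $II_{n,1}$ with $n>25$, they are not available at all.

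Here we give a relation between simple roots and modular forms which needs neither a Weyl vector nor reflectivity. Symmetric functions on the simple roots, taken modulo linear functions, turn out to be linear functionals on a space of cusp forms. For the elliptic type one gets all functionals. For $II_{n,1}$ we determine which functionals can occur, and this extends the transitivity in Conway's theorem [C] to all higher dimensions.

The upper bounds use the theorem of Bergeron, Li, Millson and Moeglin on special cycles (Theorem 4.1), and through it Arthur's classification. The lower bound for the elliptic type does not use it.

## 1. Simple roots of hyperbolic lattices and cusp forms: formulations

Let $S$ be an even lattice of signature $(n,1)$. Our sign is opposite to that of [N3], so roots have positive square. Put $V=S\otimes\mathbb R$, $Q(v)=v^2/2$ and $D=S^*/S$. Let $l(S)$ be the least number of generators of $D$. We assume throughout that
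$$\operatorname{rk}S\ge l(S)+5.\tag{1.1}$$

Let $V^+$ be one half of the cone $x^2<0$, and let $O^+(S)$ be its stabilizer in $O(S)$. Let $\Gamma_0$ be the kernel of the action of $O^+(S)$ on $D$. Fix a group $\Gamma$ with $\Gamma_0\subset\Gamma\subset O^+(S)$, and let $W$ be generated by the reflections in $\Gamma$. The reflections in $\Gamma_0$ are those in the vectors of square $2$.

Let $\mathcal M$ be a fundamental polyhedron of $W$ in the hyperbolic space $V^+/\mathbb R_{>0}$. Denote by $P(\mathcal M)$ its set of primitive simple roots and by $A(\mathcal M)$ its stabilizer in $\Gamma$. Then $\Gamma=W\rtimes A(\mathcal M)$. The polyhedron has *elliptic type* if $A(\mathcal M)$ is finite. Put
$$N=\#\big(P(\mathcal M)/A(\mathcal M)\big),\qquad r=\dim V^{A(\mathcal M)}.$$
Thus $r=0$ unless $\mathcal M$ has a generalized lattice Weyl vector.

Put $\kappa=1+\operatorname{rk}S/2$. Let $\mathfrak S(S)$ be the space of cusp forms of weight $\kappa$ for the Weil representation of $Mp_2(\mathbb Z)$ on $\mathbb C[D]$. Such a form has an expansion
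$$f=\sum_{\delta\in D}\ \sum_{0<m\equiv Q(\delta)\ (1)}a_f(m,\delta)\,q^m\mathfrak e_\delta ,\qquad a_f(m,-\delta)=a_f(m,\delta).$$
The group $\Gamma$ acts on $\mathfrak S(S)$ through $D$.

**Basic Theorem 1.1.** *For every $S$ satisfying (1.1) and every $\Gamma$ as above,*
$$N\le r+\dim\mathfrak S(S)^\Gamma .$$
*If $\mathcal M$ has elliptic type, equality holds.*

*Idea of Proof.* We show that $N-r$ is the dimension of the kernel of $H^1(\Gamma,V)\to H^1(A(\mathcal M),V)$. The space $H^1(\Gamma,V)$ is spanned by classes of invariant systems of hyperplanes. A relation between these classes is an invariant piecewise linear function. We compute its Fourier coefficients at the boundary of the hyperbolic space and find the coefficients of a Poincaré series. See Sect. 4.1 for details.

Table 1 compares the theorem with known polyhedra [N2], [Ko], [C]. Here $S_k$ is the space of cusp forms of weight $k$ for $SL_2(\mathbb Z)$. For half-integral $\kappa$ the identification is the Shimura correspondence.

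**Table 1**

| $S$ | $\#P(\mathcal M)$ | $\#A(\mathcal M)$ | $N$ | $r$ | $\mathfrak S(S)$ | $\dim\mathfrak S(S)$ |
|---|---|---|---|---|---|---|
| $U\oplus E_7$ | 9 | 1 | 9 | 9 | $S_{10}$ | 0 |
| $U\oplus E_8$ | 10 | 1 | 10 | 10 | $S_6$ | 0 |
| $U\oplus E_8\oplus A_1$ | 12 | 1 | 12 | 11 | $S_{12}$ | 1 |
| $U\oplus E_8\oplus E_7$ | 19 | 2 | 10 | 9 | $S_{18}$ | 1 |
| $U\oplus 2E_8$ | 19 | 2 | 10 | 10 | $S_{10}$ | 0 |
| $U\oplus 2E_8\oplus A_1$ | 24 | 6 | 6 | 5 | $S_{20}$ | 1 |
| $U\oplus 3E_8$ | $\infty$ | $\infty$ | 1 | 1 | $S_{14}$ | 0 |

For the even unimodular lattice $II_{n,1}$, $n\equiv1\bmod 8$, the Basic Theorem gives about $n/24$ orbits at most. The exact answer is as follows.

**Theorem 1.2.** *Let $S=II_{n,1}$ with $n\ge25$. Then $A(\mathcal M)$ is transitive on $P(\mathcal M)$. In particular, all facets of $\mathcal M$ are congruent.*

For $n=9$ and $n=17$ there are ten orbits.

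**Theorem 1.3.** *Let $X$ be a complex projective K3 surface such that $S=\operatorname{NS}(X)(-1)$ satisfies (1.1). Let $G$ be its group of symplectic automorphisms. The number of $G$-orbits of smooth rational curves on $X$ is at most*
$$\operatorname{rk}\operatorname{NS}(X)^G+\dim\mathfrak S(S),$$
*with equality if $\operatorname{Aut}X$ is finite. Moreover, $\dim\mathfrak S(S)\le\#(D/\pm1)$.*

By [Br2] and [BLMM], $1+\dim\mathfrak S(S)$ is the Picard number of the modular variety of $U\oplus S$ for the stable orthogonal group. This is the variety which arithmetic mirror symmetry [GN] attaches to $S$. So for finite $\operatorname{Aut}X$, the number $N-r+1$, read from the curves on $X$, is the Picard number of the mirror moduli space.

Call $J\subset P(\mathcal M)$ *elliptic* if its Gram matrix is positive definite. Let $G_k(\mathcal M)$ be the space of real functions $a$ on the elliptic $k$-element subsets with the following property. For every elliptic $I$ with $k-1$ elements,
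$$\sum_\alpha a(I\cup\{\alpha\})\,\alpha\in\operatorname{span}I, \tag{1.2}$$
the sum being over $\alpha\notin I$ with $I\cup\{\alpha\}$ elliptic. In the theory of polytopes such functions are called stresses. The space $G_1(\mathcal M)$ consists of the linear relations between simple roots.

**Theorem 1.4.** *Let $\mathcal M$ have elliptic type, and suppose that $3k<n$ and $\operatorname{rk}S\ge l(S)+2k+3$. Then $G_k(\mathcal M)^{A(\mathcal M)}\otimes\mathbb C$ embeds in the space of Siegel modular forms of genus $k$ and weight $\kappa$ for the Weil representation on $\mathbb C[D^k]$.*

For example, the simple roots of $II_{17,1}$ satisfy one relation $\sum a_\alpha\alpha=0$, which equates the null vectors of the two subdiagrams $\widetilde E_8$. The symmetry of the diagram changes its sign. Hence $a(\{\alpha,\beta\})=a_\alpha a_\beta$ is a non-zero invariant element of $G_2(\mathcal M)$. It gives a non-zero Siegel modular form of genus $2$ and weight $10$.

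## 2. Cocycles of simple roots and of walls: general results

### 2.1. Simple roots

**Proposition 2.1.** *There is an exact sequence*
$$0\to V^{A(\mathcal M)}\to\mathbb R^{P(\mathcal M)/A(\mathcal M)}\to H^1(\Gamma,V)\to H^1(A(\mathcal M),V).$$

*Proof.* Let $a$ be an $A(\mathcal M)$-invariant function on $P(\mathcal M)$. Consider the affine reflections $\sigma_\alpha(x)=s_\alpha(x)+a(\alpha)\alpha$ of $V$. The fixed hyperplane of $\sigma_\alpha$ is $2(x,\alpha)/\alpha^2=a(\alpha)$.

If $\alpha\neq\beta$ and $s_\alpha s_\beta$ has finite order, then $\sigma_\alpha$ and $\sigma_\beta$ have a common fixed point. So $\sigma_\alpha\sigma_\beta$ has the same order. By the Coxeter presentation we obtain an affine action of $W$. Together with the linear action of $A(\mathcal M)$, it gives an affine action of $\Gamma$. Its translation part is a cocycle $z_a$ vanishing on $A(\mathcal M)$.

The class of $z_a$ is zero exactly when this action has a fixed point $\rho$. This means that $\rho\in V^{A(\mathcal M)}$ and $a(\alpha)=2(\rho,\alpha)/\alpha^2$. The map $\rho\mapsto a$ is injective because $V^\Gamma=0$.

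Conversely, a class which restricts to zero on $A(\mathcal M)$ contains a cocycle $z$ vanishing on $A(\mathcal M)$. From $s_\alpha^2=1$ we get $z(s_\alpha)=a(\alpha)\alpha$ for some number $a(\alpha)$. For $g\in A(\mathcal M)$ we have $z(gs_\alpha g^{-1})=gz(s_\alpha)$. So $a$ is invariant and $z=z_a$. ∎

### 2.2. Walls

A *weight* is a finitely supported function $c(m,\delta)=c(m,-\delta)$ on the pairs with $0<m\equiv Q(\delta)\bmod1$. It defines a functional on $\mathfrak S(S)$,
$$\ell_c(f)=\sum c(m,\delta)\,a_f(m,\delta).$$
For $v\in S^*$ put $c(v)=c(Q(v),v+S)$, with $c(v)=0$ if $Q(v)\le0$. The *walls* $v^\perp$ with $c(v)\ne0$ form a locally finite family in $V^+$. For $x,x'\in V^+$ off the walls put
$$\omega_c(x,x')=\sum_{(v,x)<0<(v,x')}c(v)\,v=\frac14\sum_v c(v)\big(\operatorname{sgn}(v,x')-\operatorname{sgn}(v,x)\big)v .$$
Then $\gamma\mapsto\omega_c(x,\gamma x)$ is a cocycle. Its class $[c]\in H^1(\Gamma_0,V\otimes\mathbb C)$ does not depend on $x$. It is Poincaré dual to the sum of the walls $v^\perp$ with coefficients $c(v)v$ (see [JM]).

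We have $[c]=0$ exactly when there is a $\Gamma_0$-equivariant function $\rho$, locally constant off the walls, with $\rho(x')-\rho(x)=\omega_c(x,x')$. In that case
$$\phi(x)=(\rho(x),x)\tag{2.1}$$
extends to a continuous, piecewise linear, $\Gamma_0$-invariant function on $V^+$.

### 2.3. Walls at a cusp

Let $S=\Lambda\oplus U$, where $\Lambda$ is positive definite of rank $d=n-1$. Then $\kappa=d/2+2$. We write vectors as $(\lambda,k,j)$ with $Q(\lambda,k,j)=Q(\lambda)-kj$. Choose the sign of the basis of $U$ so that the vectors
$$x(\mu,y)=\big(\mu,\ 1,\ Q(\mu)+y^2/2\big),\qquad \mu\in\Lambda\otimes\mathbb R,\quad y>0,$$
lie in $V^+$. For $\xi\in\Lambda$ the translation
$$t_\xi(\lambda,k,j)=\big(\lambda+k\xi,\ k,\ j+(\lambda,\xi)+kQ(\xi)\big)$$
belongs to $\Gamma_0$ and takes $x(\mu,y)$ to $x(\mu+\xi,y)$. For $v=(\lambda,k,j)$ with $Q(v)=m$ we have
$$(v,x(\mu,y))=\begin{cases}(\lambda,\mu)-j,&k=0,\\[2pt] \frac k2\big(2m/k^2-y^2-|\mu-\lambda/k|^2\big),&k\ne0.\end{cases}\tag{2.2}$$

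For a harmonic quadratic form $P$ on $\Lambda\otimes\mathbb R$, the series $\theta_{\Lambda,P}=\sum_{\lambda\in\Lambda^*}P(\lambda)q^{Q(\lambda)}\mathfrak e_{\lambda+\Lambda}$ belongs to $\mathfrak S(S)$. The next lemma is an analogue of the local obstruction of Bruinier and Freitag [BF].

**Lemma 2.2.** *If $[c]$ restricts to zero on the translations $t_\xi$, then $\ell_c(\theta_{\Lambda,P})=0$ for all such $P$.*

*Proof.* Take $x=x(\mu,y)$ with $y$ large. By (2.2), only walls with $k=0$ separate $x$ from $t_\xi x$. For a given $\lambda$ with $(\lambda,\xi)>0$ there are $(\lambda,\xi)$ of them. So the $\Lambda$-component of $\omega_c(x,t_\xi x)$ is $\frac12\sum_{\lambda\in\Lambda^*}c(\lambda)(\lambda,\xi)\lambda$.

The $\Lambda$-component of a coboundary $t_\xi\rho-\rho$ is a fixed multiple of $\xi$. Hence the tensor $\sum c(\lambda)\,\lambda\otimes\lambda$ is scalar, and $\sum c(\lambda)P(\lambda)=0$. ∎

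### 2.4. Orbits of walls

We say that $v\in S^*$ has *type* $(m,\delta)$ if $Q(v)=m>0$ and $v\in\delta$.

**Lemma 2.3.** *For $0<m\equiv Q(\delta)\bmod 1$, the primitive vectors of $S^*$ of type $(m,\delta)$ form exactly one $\Gamma_0$-orbit. Each of them lies in $\Lambda^*$ for some splitting $S=\Lambda\oplus U$.*

*Proof.* We use two results of Nikulin [N1, 1.13.5 and 1.14.2] on an even indefinite lattice $K$. If $\operatorname{rk}K\ge l(K)+3$, then $K$ splits off $U$. If $\operatorname{rk}K\ge l(K)+2$, then $K$ is determined by its signature and discriminant form, and all automorphisms of this form lift to $K$.

Write $S=\Lambda_0\oplus U$ and take $\lambda\in\Lambda_0^*$ in the class $\delta$. Then $(\lambda,1,Q(\lambda)-m)$ is primitive of type $(m,\delta)$.

Let $v$ be any such vector, and put $K=v^\perp\cap S$. The radical of $K/pK$ has dimension at most one more than the radical of $S/pS$. So $l(K)\le l(S)+1\le\operatorname{rk}K-3$. Thus $K$ splits off $U$, which proves the second statement.

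Let $v'$ be another such vector, with complement $K'$. By Eichler's criterion [GHS, Prop. 3.3], some isometry $g$ of $S\oplus U$, trivial on $D$, takes $v$ to $v'$. It identifies the discriminant forms of $K$ and $K'$. Lift this identification to an isometry $h:K\to K'$ and put $h(v)=v'$.

Then $h$ and $g$ induce the same map on the discriminant group of $(\mathbb Qv\cap S)\oplus K$. So $h$ preserves $S$ and is trivial on $D$. If $h$ does not preserve $V^+$, compose it with $-1$ on a summand $U\subset K$. ∎

## 3. Relations between walls. Application to cusp forms

**Theorem 3.1.** *For any weight $c$, we have $[c]=0$ if and only if $\ell_c=0$.*

The "if" part is due to Borcherds. Close relatives of the other part are the converse theorems of Bruinier [Br1] and Barnard [Ba], and the injectivity theorem of Metzler and Zuffetti [MZ]. We give a direct proof, in the spirit of Zagier's calculation with sums of quadratic polynomials [Za].

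*Proof.* Suppose $\ell_c=0$. By [B2, Thm. 3.1], there is a weakly holomorphic form of weight $2-\kappa$, for the dual Weil representation, with polar part $\sum c(m,\delta)q^{-m}\mathfrak e_\delta$. By [B1, Sect. 6 and Thm. 10.3], its theta lift defines a $\Gamma_0$-invariant piecewise linear function on $V^+$. The gradient of this function changes from $x$ to $x'$ by a fixed non-zero multiple of $\omega_c(x,x')$. Hence $[c]=0$.

Suppose $[c]=0$. We may assume that $c$ is real. Let $\phi$ be the function (2.1). Fix a splitting $S=\Lambda\oplus U$ and a primitive vector $\nu\in\Lambda^*$, of type $(l,\varepsilon)$. Put $e(t)=\exp(2\pi it)$ and
$$F(y)=|D|^{-1/2}\int_{\Lambda\otimes\mathbb R/\Lambda}\phi(x(\mu,y))\,e((\nu,\mu))\,d\mu .$$

*Step 1: $F(y)\to0$ as $y\to0$.* Let $\Pi\subset V^+$ be the Dirichlet cone of $\Gamma_0$ with a generic centre $x_0$. It defines a finite-sided polyhedron of finite volume.

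Only finitely many walls meet $\Pi$. Indeed, a small horoball at an infinite vertex meets only walls through that vertex, and these are locally finite on the horosphere. So $\rho$ is bounded on $\Pi$, and $|\phi(x)|\le C|(x_0,x)|$ there. By invariance,
$$|\phi(x)|\le C\min_{\gamma\in\Gamma_0}|(\gamma x_0,x)|\qquad(x\in V^+).$$

For $x=x(\mu,y)$ the right side is increasing in $y$, and it is bounded for $y\le1$. If $\mu\notin\Lambda\otimes\mathbb Q$, the vertical geodesic over $\mu$ returns to a fixed compact part of the quotient at arbitrarily small values of $y$. At these values the right side is $O(y)$. Dominated convergence gives the claim.

*Step 2: calculation of $F(y)$.* Write $\phi=\psi+B$, where
$$B(x)=\sum_{v=(\lambda,k,j),\ k>0}c(v)\max\big(0,(v,x)\big).$$
This sum is locally finite and invariant under translations. The function $\psi$ is linear off the walls with $k=0$, and the coordinate $k$ of its gradient is constant. By (2.2), its Laplacian in $\mu$ is
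$$\text{const}+\frac12\sum_{\lambda\in\Lambda^*}c(\lambda)\,\lambda^2\sum_{j\in\mathbb Z}\delta_0\big((\lambda,\mu)-j\big),$$
where $\delta_0$ is the Dirac distribution. The inner sum equals $\sum_{t\in\mathbb Z}e(t(\lambda,\mu))$. Since $\nu$ is primitive, $\psi$ contributes $-c(\nu)/4\pi^2$ to $F(y)$.

The Fourier transform of $\max(0,R^2-|\mu|^2)$ on $\mathbb R^d$ is $\pi^{-1}(R/|\nu|)^{\kappa-1}J_{\kappa-1}(2\pi R|\nu|)$. Put
$$K_k(m,\delta)=\sum_{\substack{\lambda\in(\delta+\Lambda)/k\Lambda\\ Q(\lambda)\equiv m\ (k)}}e\big((\lambda,\nu)/k\big),\qquad R^2=\max(0,\,2m/k^2-y^2).$$
Unfolding $B$ and using (2.2), we get
$$F(y)=-\frac{c(\nu)}{4\pi^2}+\frac1{2\pi|D|^{1/2}}\sum_{m,\delta}c(m,\delta)\sum_{k\ge1}k\,K_k(m,\delta)\Big(\frac R{|\nu|}\Big)^{\kappa-1}J_{\kappa-1}(2\pi R|\nu|).\tag{3.1}$$

*Step 3: $K_k$ is a Kloosterman sum.* Let $M=\begin{pmatrix}a&b\\k&h\end{pmatrix}\in SL_2(\mathbb Z)$ with $k>0$, lifted to $Mp_2(\mathbb Z)$ by the principal square root. By Shintani's formula [Sh, Prop. 1.6], the unitary matrix of $M$ in the Weil representation has entries
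$$w_{\delta\varepsilon}(M)=i^{-d/2}k^{-d/2}|D|^{-1/2}\sum_{\lambda\in(\delta+\Lambda)/k\Lambda}e\Big(\frac{aQ(\lambda)-(\lambda,\nu)+hQ(\nu)}k\Big).$$
Let $H_k(m,\delta)$ be the sum of $\overline{w_{\delta\varepsilon}(M)}\,e((ma+lh)/k)$ over $h\in(\mathbb Z/k)^\times$. Since $l=Q(\nu)$,
$$H_k(m,\delta)=i^{d/2}k^{-d/2}|D|^{-1/2}\sum_{a\in(\mathbb Z/k)^\times}\sum_\lambda e\Big(\frac{a(m-Q(\lambda))+(\lambda,\nu)}k\Big).$$

Suppose $t=\gcd(a,k)>1$. The substitution $\lambda\mapsto\lambda+(k/t)\xi$, $\xi\in\Lambda$, multiplies the inner sum by $e((\xi,\nu)/t)$. As $\nu$ is primitive, that sum vanishes. So we may let $a$ run through all of $\mathbb Z/k$, and we obtain
$$H_k(m,\delta)=i^{d/2}k^{1-d/2}|D|^{-1/2}K_k(m,\delta).\tag{3.2}$$

Since $|H_k|\le k$, it follows that $K_k=O(k^{d/2})$. Also $|J_{\kappa-1}(t)|\le t^{\kappa-1}$. So the $k$-th term of (3.1) is $O(k^{-1-d/2})$ uniformly in $y$. We may therefore let $y\to0$ termwise. By Step 1,
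$$c(\nu)=\frac{2\pi}{|D|^{1/2}}\sum_{m,\delta}c(m,\delta)\Big(\frac ml\Big)^{\frac{\kappa-1}2}\sum_{k\ge1}k^{-d/2}K_k(m,\delta)\,J_{\kappa-1}\Big(\frac{4\pi\sqrt{ml}}k\Big).\tag{3.3}$$

*Step 4: the Poincaré series.* Let $g\in\mathfrak S(S)$ be the Poincaré series obtained by summing the transforms of $\sum c(m,\delta)m^{\kappa-1}q^m\mathfrak e_\delta$ over $\{\pm\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)\}\backslash SL_2(\mathbb Z)$. It converges because $\kappa>2$. Petersson's formulae (see [Br1, Sect. 1.2]) say that $\langle f,g\rangle$ is a fixed positive multiple of $\ell_c(f)$, and that
$$\frac{a_g(l,\varepsilon)}{l^{\kappa-1}}=c(l,\varepsilon)+2\pi i^{-\kappa}\sum_{m,\delta}c(m,\delta)\Big(\frac ml\Big)^{\frac{\kappa-1}2}\sum_{k\ge1}\frac{H_k(m,\delta)}k\,J_{\kappa-1}\Big(\frac{4\pi\sqrt{ml}}k\Big).$$
We have $i^{d/2-\kappa}=-1$. So (3.2) and (3.3) give $a_g(l,\varepsilon)=0$. By Lemma 2.3, every pair $(l,\varepsilon)$ occurs for some $\Lambda$ and $\nu$. Hence $g=0$ and $\ell_c=0$. ∎

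## 4. Simple roots of hyperbolic lattices and cusp forms: proofs

We use the following known result.

**Theorem 4.1** (Bergeron, Li, Millson, Moeglin). *Let $\Gamma'\subset O^+(S)$ be a neat congruence subgroup, and let $3k<n$. Then $H^k(\Gamma',\wedge^kV)$ is spanned by the Poincaré duals of the totally geodesic cycles $\langle v_1,\dots,v_k\rangle^\perp$ with coefficients $v_1\wedge\dots\wedge v_k$. Here $v_1,\dots,v_k\in S\otimes\mathbb Q$ have a positive definite Gram matrix.*

For compact quotients and for cuspidal classes, with coefficients, see [BMM, Thms. 1.7 and 1.14]. The extension to non-compact quotients is [BLMM, Thm. 1.10 and Cor. 1.12]. It is written out there for trivial coefficients, and the case of non-trivial coefficients is stated in the paragraph after Cor. 1.12. We use the numbering of the arXiv versions. In these degrees every class is represented by a square-integrable harmonic form [Zu].

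### 4.1. Proof of Basic Theorem 1.1

By (1.1) we have $n\ge4$, so Theorem 4.1 applies with $k=1$. Take $\Gamma'$ normal in $\Gamma_0$ and average over $\Gamma_0/\Gamma'$. Thus $H^1(\Gamma_0,V)$ is spanned by the classes of $\Gamma_0$-orbits of rational hyperplanes.

By Lemma 2.3, such an orbit consists of the hyperplanes $v^\perp$ with $v$ primitive of a given type $(m,\pm\delta)$. Now consider the class defined by all vectors of type $(m,\pm\delta)$, primitive or not. It is the class of this orbit plus a combination of classes of orbits of types $(m/t^2,\pm\delta')$, $t\ge2$. By induction on $m$, the classes $[c]$ span $H^1(\Gamma_0,V\otimes\mathbb C)$.

The functionals $\ell_c$ span $\mathfrak S(S)^*$. So, by Theorem 3.1, $[c]\mapsto\ell_c$ is an isomorphism
$$H^1(\Gamma_0,V\otimes\mathbb C)\cong\mathfrak S(S)^*.\tag{4.1}$$
It commutes with $O^+(S)$. Taking invariants of the finite group $\Gamma/\Gamma_0$, we get $\dim H^1(\Gamma,V)=\dim\mathfrak S(S)^\Gamma$.

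Proposition 2.1 now gives the inequality. If $A(\mathcal M)$ is finite, then $H^1(A(\mathcal M),V)=0$ and we have equality. ∎

### 4.2. Proof of Theorem 1.2

Call an even unimodular positive definite lattice *rootless* if it has no vectors of square $2$. Rootless lattices exist in ranks $24$, $32$ and $40$. In rank $48$ there is also an even unimodular lattice $P_{48}$ of minimum $6$ (see [CS]).

**Lemma 4.2.** *Let $8\mid d$. The series $\theta_{\Lambda,P}$, with $\Lambda$ rootless of rank $d$ and $P$ harmonic of degree $2$, span the space of forms $f\in S_{d/2+2}$ with $a_f(1)=0$.*

*Proof.* Write $E=E_4$. The forms in question, for all $d$ together, make up $E_6\Delta^2\,\mathbb C[E,\Delta]$. Let $E_6\Delta^2\,T$ be the span of all the series $\theta_{\Lambda,P}$. We must show that $T=\mathbb C[E,\Delta]$.

Let $\mathcal R$ be the span of the ordinary theta series of rootless lattices, including $1$. Orthogonal sums show that $\mathcal R$ is a ring and that $T$ is an $\mathcal R$-module. The ring $\mathcal R$ contains
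$$\theta_{24}=E^3-720\Delta,\qquad\theta_{32}=E^4-960E\Delta,\qquad\theta_{40}=E^5-1200E^2\Delta .$$
It also contains $\Delta^2$, a non-zero multiple of $\theta_{24}^2-\theta_{P_{48}}$.

Let $\Lambda_1,\Lambda_2$ be rootless, with theta series $f_1,f_2$ of weights $k_1,k_2$. The polynomial $k_2Q(\lambda_1)-k_1Q(\lambda_2)$ on $\Lambda_1\oplus\Lambda_2$ is harmonic. Its theta series is
$$[f_1,f_2]=k_2f_1'f_2-k_1f_1f_2',\qquad f'=q\,df/dq .$$
This bracket is a derivation in each argument, and $[E,\Delta]=-4E_6\Delta$. Therefore
$$\frac1\Delta\,\frac{\partial(f_1,f_2)}{\partial(E,\Delta)}\in T\qquad\text{for all } f_1,f_2\in\mathcal R .$$

Apply this to the pairs $(\theta_{24},\theta_{32})$, $(\theta_{24},\theta_{40})$, $(\theta_{24},\Delta^2)$ and $(\theta_{32},\Delta^2)$. We obtain non-zero multiples of
$$1,\qquad E,\qquad E^2,\qquad E^3-240\Delta .$$
Hence $T$ also contains
$$(E^3-240\Delta)-\theta_{24}=480\Delta,\qquad \theta_{24}E-\theta_{32}=240E\Delta,\qquad \theta_{24}E^2-\theta_{40}=480E^2\Delta .$$
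The six monomials $E^i\Delta^j$, $i\le2$, $j\le1$, generate $\mathbb C[E,\Delta]$ as a module over $\mathbb C[\theta_{24},\Delta^2]\subset\mathcal R$. ∎

Now let $S=II_{n,1}$ and $d=n-1\ge24$. Here $\Gamma=\Gamma_0$.

Every rootless $\Lambda$ of rank $d$ gives a splitting $S=\Lambda\oplus U$ and an isotropic vector $u=(0,0,1)$. No root is orthogonal to $u$. By (2.2), a small horoball at $u$ meets no mirror. After applying an element of $W$, we may assume that this horoball lies in $\mathcal M$. Then all translations $t_\xi$ belong to $A(\mathcal M)$.

Let $a$ be an $A(\mathcal M)$-invariant function on $P(\mathcal M)$. By (4.1), the class of $z_a$ equals $[c]$ for some weight $c$. It vanishes on $A(\mathcal M)$. By Lemma 2.2, $\ell_c(\theta_{\Lambda,P})=0$ for all rootless $\Lambda$. By Lemma 4.2, $\ell_c$ is a multiple of the functional $f\mapsto a_f(1)$. So Proposition 2.1 gives
$$N\le r+\min(1,\dim S_{d/2+2}).$$

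The vectors fixed by all $t_\xi$ form the line $\mathbb Ru$, so $V^{A(\mathcal M)}\subset\mathbb Ru$. For $d=24$ we have $r\le1$ and $S_{14}=0$.

For $d\ge32$ there are two non-isometric rootless lattices of rank $d$. For $d=32$ and $40$ see [K] and [O]. For $d=48$ take $P_{48}$ and the sum of two Leech lattices. For larger $d$ add Leech lattices to these. Non-isometric lattices give different lines $\mathbb Ru$, so $r=0$.

In both cases $N\le1$. ∎

### 4.3. Proof of Theorem 1.3

Take $\Gamma=\Gamma_0$, and let $\mathcal M$ be defined by the nef cone. Then $P(\mathcal M)$ is the set of classes of smooth rational curves. By the Torelli theorem, the image of $G$ in $O(S)$ is $A(\mathcal M)$. So the first statement is Basic Theorem 1.1.

Suppose that $f\in\mathfrak S(S)$ has $a_f(m,\delta)=0$ for all $m\le\kappa/12$. Then the norm of $f/\eta^{2\kappa}$ is an invariant subharmonic function which tends to zero at the cusp. Hence $f=0$. Since $\kappa\le11$, each class $\pm\delta$ has at most one index $m$ in $(0,\kappa/12]$. This gives the last statement. ∎

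### 4.4. Proof of Theorem 1.4

Put $L=\wedge^kV$. For elliptic $J$, let $L^J$ be the space of $z\in L$ with $s_\alpha z=-z$ for all $\alpha\in J$.

The Davis complex of $W$ is contractible [D]. It has one orbit of cells for each elliptic $J$. The stabilizer of such a cell is the finite group $W_J$, which acts on its orientation by the sign character. Hence $H_*(W,L)$ is computed by the complex with terms $\bigoplus_{|J|=j}L^J$. After dividing each cell by $|W_J|$, the differential is the signed sum of the inclusions $L^J\subset L^I$, $I\subset J$.

We have $s_\alpha z=-z$ exactly when $\alpha\wedge z=0$. So $L^J=0$ for $|J|>k$, and for $|J|=k$ the space $L^J$ is spanned by the exterior product of the roots in $J$. The condition for a $k$-chain to be a cycle is (1.2). Thus $H_k(W,L)=G_k(\mathcal M)$. Since $A(\mathcal M)$ is finite,
$$H_k(\Gamma,L)=G_k(\mathcal M)^{A(\mathcal M)}.$$
This space embeds in $H_k(\Gamma_0,L)$ by transfer.

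Let $T$ be a positive definite matrix of size $k$, and let $\delta\in D^k$. Denote by $Z(T,\delta)\in H^k(\Gamma_0,L)$ the sum of the cycles of Theorem 4.1 over the $k$-tuples in $S^*$ with Gram matrix $2T$ and classes $\delta$. By the theorem of Funke and Millson [FM, Sect. 7], for $z\in H_k(\Gamma_0,L\otimes\mathbb C)$ the numbers $\langle z,Z(T,\delta)\rangle$ are the non-singular Fourier coefficients of a Siegel modular form of weight $\kappa$, depending linearly on $z$. It remains to show that the classes $Z(T,\delta)$ span $H^k(\Gamma_0,L)$.

Consider the tuples with given $(T,\delta)$ which are bases of primitive sublattices of $S^*$. Any two of them are $\Gamma_0$-equivalent. To see this, use Lemma 2.3 to make their first vectors equal to the same $v$. Then project the other vectors to $(v^\perp\cap S)^*=S^*/\mathbb Zv$ and repeat. Each step lowers $\operatorname{rk}-l$ by at most $2$, so (1.1) holds at all $k$ steps.

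As in Sect. 4.1, induction on $\det T$ shows that the $Z(T,\delta)$ span the classes of all orbits of cycles. By Theorem 4.1 they span $H^k(\Gamma_0,L)$. ∎
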